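# Sharp asymptotics for the percolation transition of preferential attachment and other growing random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest percolation cluster near the threshold in preferential attachment graphs, uniform attachment graphs and γ-growing random graphs. We show that the transition has infinite order and that the giant cluster has density $(\kappa_c+o(1))\exp(-A/\sqrt{p-p_c})$. This formula stays valid down to the critical window, which proves a conjecture of Jorritsma, Maillard and Mörters. At $p_c$, the largest cluster divided by $\sqrt n/\log n$ converges almost surely to a positive limit, which also governs the critical window. The proofs extend the weighted-colour Pólya urn of Desmarais, Holmgren and Wagner from trees to graphs.

## 1. Models and results

**Model PA.** Fix $m\ge2$ and $0\le\alpha<1/m$. Start from a fixed finite graph with positive vertex weights. Each new vertex sends $m$ edges to older vertices, one after another. Each edge chooses its target with probability proportional to the current weight, and raises that weight by $\alpha$. The new vertex gets weight 1. Each edge is independently open with probability $p$.

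For $\alpha=1/(m+\delta)$ with $\delta>0$, this is the standard sequential model with attachment proportional to degree plus $\delta$ (model (d) of [9]). For $\alpha=0$ it is uniform attachment. For $\delta\le0$ the threshold is zero [9].

**Model IE** (the γ-growing graph of [10]). Fix $0\le\gamma<1/2$. Vertices $i<j$ are joined by an open edge independently with probability $p\,i^{-\gamma}j^{\gamma-1}$. The case $\gamma=0$ is Dubins' uniformly grown graph.

Couple all $p\in(0,1)$ by uniform marks. A *cluster* is a component of the open subgraph, and $L_n(p)$ is the largest cluster size when there are $n$ vertices.

We treat both models together. In PA put $\gamma=0$, $\lambda=1+m\alpha$ and $\nu=m$. In IE put $\alpha=0$ and $\lambda=1/(1-\gamma)$, and let $\nu$ be Poisson with mean $\lambda$. Let $G(z)=\mathbb Ez^\nu$, $m_1=G'(1)$ and $m_2=G''(1)$. Then $1\le\lambda<2$ and $\lambda(1-\gamma)=1+\alpha m_1$. Define
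$$a=\gamma+\frac{m_1(\alpha+p)}\lambda,\quad b=\frac{m_2p^2}\lambda,\quad c=\frac{1+\alpha}\lambda,\quad d=\frac{1-m_1p}\lambda,\quad \omega^2=bc-\frac{(d-a)^2}4 .$$
Note that $a+d=1$. Let $p_c$ solve $d-a=2\sqrt{bc}$. Then $\omega$ is imaginary just below $p_c$ and positive just above it, and $\pi/(2\omega(p_c+\varepsilon))=A/\sqrt\varepsilon+O(\sqrt\varepsilon)$. Explicitly,
$$\text{PA:}\quad p_c=\frac{1-m\alpha}{2\big(m+\sqrt{m(m-1)(1+\alpha)}\big)},\qquad A=\frac{\pi(1+m\alpha)}{2\sqrt{1-m\alpha}\,\big(m(m-1)(1+\alpha)\big)^{1/4}};$$
$$\text{IE:}\quad p_c=\frac{1-2\gamma}4,\qquad A=\frac\pi{2\sqrt{1-2\gamma}}.$$

It is known, and follows again below, that $L_n(p)/n\to\theta(p)$ in probability, with $\theta(p)>0$ exactly when $p>p_c$. The following theorems hold in both models.

**Theorem 1 (the giant cluster).** There is a function $\kappa$, real-analytic and positive near $p_c$, such that
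$$\theta(p)=\kappa(p)\,e^{-\pi/(2\omega)}+O(\omega^{-3}e^{-\pi/\omega})\qquad(p\downarrow p_c).$$
In particular $\theta(p_c+\varepsilon)\sim\kappa_c\,e^{-A/\sqrt\varepsilon}$, where $\kappa_c=\kappa(p_c)$. Moreover $\theta$ is $C^\infty$ near $p_c$, and all its derivatives vanish at $p_c$.

**Theorem 2 (above the window).** If $p_n\to p_c$ and $\liminf (p_n-p_c)\log^2n>4A^2$, then
$$\frac{L_n(p_n)}{n\exp(-A/\sqrt{p_n-p_c})}\longrightarrow\kappa_c\quad\text{in probability.}$$
The second largest cluster has size $o_{\mathbb P}(L_n)$.

**Theorem 3 (inside and just below the window).** There is a random variable $Z\in(0,\infty)$ such that
$$\frac{\log n}{\sqrt n}\,L_n(p_c)\longrightarrow Z\quad\text{almost surely.}$$
If $p_n\to p_c$ and $\limsup(p_n-p_c)\log^2n<4A^2$, then, with $\omega_n=\omega(p_n)$ and the same $Z$,
$$\frac{\sin(\omega_n\log n)}{\omega_n\sqrt n}\,L_n(p_n)\longrightarrow Z\quad\text{in probability.}$$

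We do not treat the boundary case $(p_n-p_c)\log^2n\to4A^2$, and we have no closed form for $\kappa_c$ or for the law of $Z$.

### Previous results

* Infinite-order transitions in growing graphs, and the form $\kappa_ce^{-A/\sqrt\varepsilon}$, were predicted non-rigorously in [4, 6, 11]. The rigorous results [2, 3, 8, 12] give at best $\theta=\exp(-(A+o(1))/\sqrt\varepsilon)$. This is also the precision recorded for IE in [10].
* For PA with $\delta>0$, Hazra, van der Hofstad and Ray [9] found $p_c$ and left the order of the transition open. Theorem 1 answers this.
* For IE, Jorritsma, Maillard and Mörters [10] proved that the ratio in Theorem 3 is tight in $(0,\infty)$. They conjectured the statement of Theorem 2 for IE [10, Conjecture 2.6], and expected similar critical behaviour in PA. We prove the conjecture, improve tightness to convergence, and obtain both results for PA.
* Banerjee, Bhamidi, van der Hofstad and Ray [1] proved almost sure scaling limits for fixed $p<p_c$ in uniform attachment with $m=2$. They announced an extension to subcritical PA.

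### Method

Desmarais, Holmgren and Wagner [5] study colourings and percolation on preferential attachment trees. They record the total *attachment weight* of each colour, which evolves as a Pólya urn, and recover vertex counts from the urn. They analyse the root cluster through a differential equation for a generating function.

We give each cluster its own colour and record its weight. The new feature in graphs is that colours merge. Mergers produce the coefficient $b$. For trees $b=0$, and $a=(p+\alpha)/(1+\alpha)$ is the root-cluster exponent in [5].

Equations like (3.3) below appear in [4, 6, 7, 11]. Section 6 borrows from [1] the idea of driving cluster growth by a stochastic approximation for the susceptibility. We also use two classical devices, Poincaré linearisation and sprinkling.

## 2. The urn of clusters

Constants may depend on the model, and are uniform for $p$ in compact subsets of $(0,1)$. We write $\mathbb E_k$ for expectation given the percolated graph at time $k$, and $\Delta$ for the increment from time $k$ to $k+1$. Let $x_*=(d-a)/(2b)$, evaluated at $p_c$. Then
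$$a+bx_*=d-bx_*=\tfrac12,\qquad c=bx_*^2\qquad\text{at }p=p_c.\tag{2.1}$$

In PA let $S_k$ be the total weight at time $k$. In IE give vertex $i$ the weight $((k+1)/i)^\gamma$ at time $k$, and put $S_k=\lambda(k+1)$, which is at least the total weight. In both cases $\Delta S_k=\lambda$. Write $W=W(\mathcal C)$ for the weight of a cluster $\mathcal C$. Vertex weights are bounded below, so $|\mathcal C|=O(W(\mathcal C))$.

Sample independently $\nu$, Bernoulli($p$) variables $\xi_j$, and vertices $V_j$ with $\mathbb P(V_j=v)=\text{weight}(v)/S_k$. With the remaining probability, $V_j$ is null. Let $\mathcal C_j$ be the cluster of $V_j$, let $W_j$ be its weight, and put $Y_j=W_j+\alpha$. A null sample has $W_j=Y_j=|\mathcal C_j|=0$.

A *regular step* has three parts.

1. Each $V_j$ with $j\le\nu$ gains weight $\alpha$.
2. A new vertex of weight 1 is joined to those $V_j$, $j\le\nu$, with $\xi_j=1$.
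3. All weights are multiplied by $(\frac{k+2}{k+1})^\gamma=1+\gamma/k+O(k^{-2})$. We call this *dilation*.

The true step differs from this only rarely, and we then call it *irregular*.

In PA, edge $j$ goes to $V_j$ with probability $S_k/(S_k+(j-1)\alpha)$. Otherwise it repeats the target of a uniformly chosen earlier edge of the same vertex.

In IE, a regular step sends independent Poisson($\pi_i$) numbers of open edges to the vertices $i$, where $\pi_i=p\,i^{-\gamma}(k+1)^{\gamma-1}$. To obtain the true law, add independent Poisson numbers of extra edges with means $-\log(1-\pi_i)-\pi_i=O(\pi_i^2)$. Here $\sum_i\pi_i^2=O(1/k)$. Also $\max_i\pi_i=O(k^{-1/2})$, so the extra edges can be obtained by thinning a Poisson$(O(k^{-1/2}))$ number of further samples $V_j$.

Both models therefore have the following two properties.

* **(I1)** If $\bar\nu$ is $\nu$ plus the number of extra edges, then $\mathbb E_k[(1+\bar\nu)^2;\text{ irregular}]=O(1/k)$.
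* **(I2)** There are an event $E$ and an integer $\nu'\ge\nu$, jointly independent of the $V_j$, such that the step is regular outside $E$ and all targets lie among $V_1,\dots,V_{\nu'}$. For each $j$, $\mathbb E(1+\nu')^j=O(1)$ and $\mathbb E[(1+\nu')^j;E]=O(k^{-1/2})$.

Pathwise bounds below suppress factors polynomial in the number of samples. These do not affect the orders of the expectations.

A *collision* occurs when two samples lie in the same cluster. The *ideal increment* of a quantity is its increment in a regular step before dilation, computed as if the $\mathcal C_j$ were distinct. In that computation the new cluster has weight $W_0=1+\sum_{j\le\nu}\xi_jY_j$.

## 3. Laplace transforms

For $s>0$ let $\bar s=\min(s,1)$ and
$$U_k(s)=\frac1{S_k}\sum_{\mathcal C}W\big(1-e^{-s(W+\alpha)}\big)=\mathbb E_k(1-e^{-sY_1}),\qquad H_k(s)=\sum_{\mathcal C}|\mathcal C|\big(1-e^{-sW}\big).$$
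Comparing $te^{-t}$ and $t^2e^{-t}$ with $1-e^{-t}$ gives
$$0\le sU_k'\le U_k,\qquad s^2|U_k''|+\big(H_k+sH_k'+s^2|H_k''|\big)/k=O(U_k).\tag{3.1}$$
Define
$$\begin{aligned}
D(s,u)&=\gamma s+\lambda^{-1}\big[m_1-m_1(1-p)e^{-\alpha s}-pe^{-(1+\alpha)s}G'(1-pu)\big],\\
N(s,u)&=\lambda^{-1}\big[u-1+e^{-(1+\alpha)s}G(1-pu)\big],\\
P(s,u)&=1-e^{-s}G(1-pu).
\end{aligned}$$
Their linear parts at the origin are $as+bu$, $du-cs$ and $s+m_1pu$.

On the strip $s\ge0$, $0\le u\le1$, the functions $D$ and $P$ are at least a constant times $\min(1,s+u)$, and $N=O(\min(1,s+u))$. Convexity of $G$ and $G'$, together with $1-zz'\le(1-z)+(1-z')$ for $z,z'\in[0,1]$, gives
$$D\le as+bu,\qquad N\ge du-cs.\tag{3.2}$$

**Lemma 4.** Suppose $U=U_k(s)\le B\bar s$. With constants depending on $B$,
$$k\,\mathbb E_k\Delta U_k(s)=D(s,U)U_k'-N(s,U)+O\Big(\frac1{k\bar s}\Big),\qquad \mathbb E_k\Delta H_k(s)=P(s,U)+D(s,U)\frac{H_k'}k+O\Big(\frac1{k\bar s}\Big).$$
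Both $k\Delta U_k(s)$ and $\Delta H_k(s)$ have conditional second moment $O(1+1/(k\bar s^2))$.

*Proof.* Let $f=We^{-s(W+\alpha)}$ and $\chi=|\mathcal C|e^{-sW}$. Evaluate $G$ and $G'$ at $1-pU$. Since $\mathbb E_ke^{-sW_0}=e^{-s}G$, the ideal increments of $\sum f$ and $\sum\chi$ have means
$$e^{-(1+\alpha)s}(G+pG'U_k')+m_1\big((1-p)e^{-\alpha s}-1\big)U_k'+m_1\alpha(1-U)$$
and
$$e^{-s}G-\lambda(D-\gamma s)H_k'/S_k .$$
Before dilation the total weight grows by $1+\alpha\nu$. By (3.1), dilation adds $\lambda\gamma(U+sU_k')+O(1/k)$ to the mean increment of $S_kU_k$, and $\gamma sH_k'/k+O(1/k)$ to that of $H_k$. The main terms now follow from $S_{k+1}\Delta U_k=\Delta(S_kU_k)-\lambda U$.

Both ideal increments are bounded by a constant times
$$1+\sum_jW_je^{-sW_j}\min\Big(1,\ s+s\sum_{i\ne j}W_i\Big).$$
In each summand, $W_je^{-sW_j}$ and the minimum are independent. Their second moments are $O(U/s^2)$ and $O(\bar s+U)$. So the ideal increments have second moment $O(1)$.

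In a regular step, the true and ideal increments differ only in terms whose clusters contain a collided cluster. Since $f,\chi=O(\bar s^{-1}e^{-sW/2})$, the difference is
$$O\Big(\bar s^{-1}\sum_{i<j}\mathbf 1_{\{\mathcal C_i=\mathcal C_j\}}e^{-sW_i/2}\Big).$$
Each summand has mean $\mathbb E_k[W_1e^{-sW_1/2}]/S_k\le U/(sS_k)=O(1/k)$. Collisions thus contribute $O(1/(k\bar s))$ to the mean and $O(1/(k\bar s^2))$ to the second moment. Irregular steps contribute the same by (I1), since all increments are $O((1+\bar\nu)/\bar s)$. ∎

Let $\phi_\tau$ be the flow of $(\dot s,\dot u)=(D,N)$.

**Lemma 5.** There is a unique solution $u=u_p:(0,\infty)\to[0,1]$ of
$$D(s,u)\,u'=N(s,u),\tag{3.3}$$
and $u'=O(1)$. Put
$$w(s)=\int_0^\infty e^{-\tau}P\big(\phi_\tau(s,u(s))\big)\,d\tau .$$
For fixed $s$, both $u_p(s)$ and $w_p(s)$ extend holomorphically to a complex neighbourhood of $p_c$.

*Proof.* We have $N(s,0)<0<N(s,1)$ and $N/D=O(1)$. So the solution through $(R,1)$ stays in $[0,1]$ on $(0,R]$ and is uniformly Lipschitz. Letting $R\to\infty$ along a subsequence gives existence.

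Put $h=1-u$. Let $D_0=m_1$ if $\alpha>0$, and $D_0=\lambda\gamma s+m_1p$ if $\alpha=0$. Then (3.3) reads $h'=(h+r(s,h,p))/D_0$. Here $r$ and $\partial_hr$ tend to 0 as $s\to\infty$, uniformly for complex $|h|\le1$ and complex $p$ near a given real value. Solutions with $|h|\le1$ on $[R,\infty)$ are exactly the fixed points of
$$h\longmapsto-\int_s^\infty\exp\Big(-\int_s^t\frac1{D_0}\Big)\frac{r(t,h(t),p)}{D_0(t)}\,dt .$$
We have $\operatorname{Re}(1/D_0)\ge\frac12|1/D_0|$ and $\int^\infty|1/D_0|=\infty$. For large $R$ the map is therefore a contraction of the unit ball in the supremum norm. This gives uniqueness and holomorphy on $[R,\infty)$, and the differential equation carries both to smaller $s$.

Finally, $w(s)=\int_s^\infty(P/D)\exp(-\int_s^t1/D)\,dt$ along the graph of $u$. This integral converges uniformly for complex $p$ near $p_c$. ∎

### Following a characteristic

Fix $n$ and $s>0$. For $0<k\le n$ put $(s_k,u_k)=\phi_{\log(n/k)}(s,u(s))$, so that $u_k=u(s_k)$ and $s_n=s$. For integer $k$ let $e_k=U_k(s_k)-u_k$.

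Suppose that $u_k$ and $U_k(s_k)$ are $O(\bar s_k)$, and that $k\bar s_k^2$ is bounded below. Then
$$\Delta s_k=-D(s_k,u_k)/k+O(s_k/k^2),\qquad \Delta u_k=-N(s_k,u_k)/k+O(k^{-2}).$$
Apply Lemma 4 at $s_{k+1}$ and expand around $s_k$ using (3.1). This gives
$$\mathbb E_ke_{k+1}=\Big(1+\frac{\beta_k}k\Big)e_k+O\Big(\frac1{k^2\bar s_k}\Big),\qquad \operatorname{Var}_ke_{k+1}=O(k^{-2}),\tag{3.4}$$
$$\mathbb E_k\Delta[H_k(s_k)]=P(s_k,u_k)+O\Big(|e_k|+\frac1{k\bar s_k}\Big),\qquad \operatorname{Var}_k\Delta[H_k(s_k)]=O(1).\tag{3.5}$$
Here, by the mean value theorem,
$$\beta_k=D_u(s_k,\tilde u)\,U_k'(s_k)-N_u(s_k,\tilde u)$$
for some $\tilde u$ between $u_k$ and $U_k(s_k)$.

Fix $s_->0$. While $s_k\ge s_-$, the assumptions hold automatically and $\beta_k=O(1)$. As $s\to\infty$ we have $D_u\to0$ and $N_u\to1/\lambda>1/2$. Since $D$ is bounded below for $s\ge s_-$, it follows that $\beta_k\le-1/2$ outside a bounded interval of $\log k$. Squaring (3.4) and iterating gives
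$$\mathbb Ee_k^2=O(k^{-3/4})\quad\text{whenever }s_k\ge s_-,\tag{3.6}$$
uniformly in $n$ and $s$.

For fixed $p$ and $s$, (3.6) and (3.5) give
$$U_n(s)\to u(s),\qquad H_n(s)/n\to w(s)\qquad\text{in probability.}\tag{3.7}$$
Hence $u$ is nondecreasing and concave, and $w(s)\ge P(s,u(s))$. The bounds $H_n/n=O(U_n)$ and, on $(0,1]$, $H_n'/n=O(U_n')$ also pass to the limit. Put $\rho=u(0+)$ and, from now on, $\theta=w(0+)$. Then
$$\theta\asymp\rho,\qquad u(s)=\rho+O(s),\qquad w(s)=\theta+O(s).\tag{3.8}$$
Section 5 identifies $\theta$ with $\lim L_n/n$.

**Lemma 6.** At $p_c$ we have $u(s)<x_*s$ for all $s>0$, and $u(s)/s\to x_*$ as $s\to0$. For $p>p_c$ we have $\rho>0$.

*Proof.* Let $\ell(s,u)=x_*s-u$. At $p_c$, (2.1) and (3.2) give
$$\dot\ell=x_*D-N\le\ell/2\tag{3.9}$$
along the graph of $u$. Since $\ell>0$ for large $s$, it is positive on the whole graph.

For any $p$, suppose $\rho=0$. By concavity, $u(s)/s$ and $u'(s)$ have a common finite limit $v\ge0$ as $s\to0$. By (3.3), $bv^2+(a-d)v+c=0$. At $p_c$ the only root is $x_*$. For $p>p_c$ there is no nonnegative root. ∎

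## 4. Proof of Theorem 1

The linearisation of $(D,N)$ at the origin is $J=\begin{pmatrix}a&b\\-c&d\end{pmatrix}$. Since $(J-\frac12)^2=-\omega^2I$,
$$e^{tJ}=e^{t/2}\big(\cos(\omega t)I+\psi(t)(J-\tfrac12)\big),\qquad\psi(t)=\frac{\sin\omega t}\omega,\tag{4.1}$$
with $\psi(t)=t$ when $\omega=0$. Above $p_c$ the origin is a focus. We show that the graph of $u$ makes about half a turn around it before reaching $s=0$.

**Linearising the flow.** For complex $p$ near $p_c$, small $\mathbf y\in\mathbb C^2$ and $\tau\ge0$, we have $\|e^{\tau J}\|=O(e^{0.6\tau})$. Gronwall's inequality gives $|\phi_{-\tau}\mathbf y|=O(e^{-0.4\tau}|\mathbf y|)$. So the $\tau$-derivative of $e^{\tau J}\phi_{-\tau}\mathbf y$ is $O(e^{-0.2\tau}|\mathbf y|^2)$. Therefore
$$\Phi(\mathbf y)=\lim_{\tau\to\infty}e^{\tau J}\phi_{-\tau}\mathbf y=\mathbf y+O(|\mathbf y|^2)$$
is holomorphic in $(\mathbf y,p)$, is invertible near 0, and satisfies $\Phi\circ\phi_{-\tau}=e^{-\tau J}\Phi$.

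Fix a small $s_->0$. The point $\mathbf y_0=(s_-,u_p(s_-))$ is small by Lemma 6, and $\mathbf q=\Phi(\mathbf y_0)$ is holomorphic in $p$ by Lemma 5.

**Nondegeneracy.** At $p_c$ we have $\ell\circ J=\ell/2$. So (3.9) gives
$$\ell(\mathbf q)=\lim_{\tau\to\infty}e^{\tau/2}\ell(\phi_{-\tau}\mathbf y_0)\ge\ell(\mathbf y_0)>0 .$$
At $p_c$ the first coordinate of $e^{tJ}\mathbf q$ is $e^{t/2}(q_1-bt\,\ell(\mathbf q))$, which has a simple zero. The implicit function theorem gives functions $t_1(p)$ and $\kappa_0(p)$, analytic near $p_c$, with
$$e^{t_1J}\mathbf q=(0,-\kappa_0).$$
Applying $\ell$ shows that $\kappa_0(p_c)=e^{t_1/2}\ell(\mathbf q)>0$.

**Computing $\rho$.** Let $p\downarrow p_c$. Then $\rho>0$. Also $\rho\to0$, because $\rho\le u_p(s)\to u_{p_c}(s)<x_*s$ for every $s$. Since $D>0$ at $(0,\rho)$, we have $(0,\rho)=\phi_{-\tau_*}\mathbf y_0$ for some finite $\tau_*>0$.

Apply the implicit function theorem to the first coordinate of $e^{tJ}\Phi(0,\rho)/\rho$. It gives $t_2=O(\rho)$ and $r=\rho+O(\rho^2)$, analytic in $(\rho,p)$, with $e^{t_2J}\Phi(0,\rho)=(0,r)$. Thus
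$$(0,r)=e^{-(\tau_*+t_1-t_2)J}(0,-\kappa_0).$$
By (4.1), $\tau_*+t_1-t_2=j\pi/\omega$ for an integer $j$, and $r=(-1)^{j+1}\kappa_0e^{-j\pi/(2\omega)}$. Since $r>0$ and $\tau_*>0$, the integer $j$ is odd and positive.

If $j\ge3$, the graph of $u$ would contain the point reached at backward time $2\pi/\omega-t_1$. That point is $\Phi^{-1}(0,-\kappa_0e^{-\pi/\omega})$, whose second coordinate is negative. This is impossible, so $j=1$ and
$$\rho=\kappa_0e^{-\pi/(2\omega)}+O(e^{-\pi/\omega}),\qquad\tau_*=\pi/\omega-t_1+t_2.$$

**Computing $\theta$.** We have $\theta=\int_0^\infty e^{-\tau}P(\phi_\tau(0,\rho))\,d\tau$ and $e^{-\tau_*}\asymp\rho^2$. For $0\le\tau\le\tau_*$, the conjugacy and (4.1) give
$$\phi_\tau(0,\rho)=e^{\tau J}(0,\rho)+O\big(\rho^2(1+\tau)^2e^\tau\big).$$
Also $\int_0^\infty e^{-\tau}e^{\tau J}d\tau=(I-J)^{-1}=J/(\frac14+\omega^2)$. Therefore
$$\theta=\frac{b+m_1pd}{\frac14+\omega^2}\,\rho+O(\rho^2\tau_*^3).$$
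Since $d>0$ at $p_c$, this proves the asymptotic formula.

**Derivatives.** We can write $\theta=F(\tau_*(p),p)$, where
$$F(\tau,p)=e^{-\tau}\Big(w_p(s_-)+\int_0^\tau e^tP\big(\Phi^{-1}(e^{-tJ}\mathbf q)\big)\,dt\Big).$$
This function is holomorphic and $O(e^{-0.4\operatorname{Re}\tau})$ for $\operatorname{Re}\tau>0$, $|\operatorname{Im}\tau|<1$ and $p$ in a fixed disc around $p_c$. By Cauchy's estimates, each partial derivative of $F$ at $(\tau_*,p)$ is $O(e^{-0.4\tau_*})$.

The quantity $t_2$ is an analytic function of $(\kappa_0e^{-\pi/(2\omega)},p)$. So each derivative of $\tau_*(p)$ is bounded by a power of $1/(p-p_c)$. By the chain rule, every derivative of $\theta$ tends to 0 as $p\downarrow p_c$. Together with the identification of $\theta$ in Section 5, this proves Theorem 1. ∎

## 5. Proof of Theorem 2

In this section either $p>p_c$ is fixed, or $p=p_n$ is as in Theorem 2. In both cases there is $\eta>0$ with $\rho\ge n^{-1/2+\eta}$ for large $n$.

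**Proposition 7.** For fixed $B\ge1$ and $s=\rho/B$,
$$U_n(s)=(1+o_{\mathbb P}(1))\,u(s),\qquad H_n(s)=(1+o_{\mathbb P}(1))\,nw(s).$$

*Proof.* For fixed $p$ this is (3.7). So let $p=p_n\to p_c$, and put $\iota=\eta/16$. We follow the characteristic ending at $s_n=\rho/B$. Constants may depend on $B$ and $\eta$.

*Step 1: the characteristic.* By concavity, $v(s)=u(s)/s$ is nonincreasing. We claim that $v$ is as close to $x_*$ as we wish on $[B'\rho,s_-]$, provided $s_-$ is small and $B'$ and $n$ are large.

The lower bound follows from $v(s)\ge v(s_-)$ and Lemmas 5 and 6. For the upper bound, (3.3) gives
$$sv'=-\frac{bv^2+(a-d)v+c}{a+bv}+O(s+u).$$
While $v$ exceeds $x_*$ by a fixed amount, the right side is at most a negative constant. Since $v(\rho)=O(1)$ by (3.8), the claim follows.

By (2.1) and $0\le U_k'\le U_k/s$, we can therefore choose $s_-$ and $B'$ so that, for $B'\rho\le s_k\le s_-$,
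$$\Big|\frac{D(s_k,u_k)}{s_k}-\frac12\Big|\le\iota,\qquad\text{and}\qquad\beta_k\le-\frac12+\iota\ \text{ if }|e_k|\le n^{-\eta/8}s_k.$$
The final range $\rho/B\le s_k\le B'\rho$ occupies a bounded interval of $\log k$. Throughout, $u_k=O(s_k)$.

Let $k_0$ be the time at which $s_k=s_-$. Integrating the first inequality gives
$$C^{-1}(k_0/k)^{1/2+\iota}\le s_k\le C(k_0/k)^{1/2-\iota}\qquad(k_0\le k\le n).$$
Taking $k=n$ shows that $k_0\ge C^{-1}n^\eta$ and $k_0=o(\rho n)$. Consequently $ks_k^2\ge C^{-1}n^{\eta-2\iota}$ on this range. Round $k_0$ down to an integer.

*Step 2: the fluctuations.* Let $X_k=e_k/s_k$, and let $\sigma$ be the first $k\ge k_0$ with $|X_k|>n^{-\eta/8}$. For $k_0\le k<\sigma$, (3.4) gives
$$\mathbb E_kX_{k+1}^2\le(1+4\iota/k)X_k^2+Cn^{2\iota-\eta}/k,$$
with $4\iota$ replaced by a constant in the final range. By (3.6), $\mathbb EX_{k_0}^2=O(n^{-3\eta/4})$. Hence
$$\mathbb EX_{n\wedge\sigma}^2\le Cn^{4\iota}\big(n^{-3\eta/4}+n^{2\iota-\eta}\log n\big)=O(n^{-\eta/2}).$$
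So $\mathbb P(\sigma\le n)=O(n^{-\eta/4})$, which proves the first assertion.

Now sum (3.5) from $k_0$ to $n\wedge\sigma$. By monotonicity, $\sum_{k\le n}P(s_k,u_k)=nw(s)+O(1)$. For $k\ge k_0$ we have $s_k=O(P(s_k,u_k))$. Also $\sum_k1/(k\bar s_k)=O(\sqrt n)$. On $\{\sigma>n\}$ we obtain
$$H_n(s)=\big(1+O(n^{-\eta/8})\big)nw(s)+O(k_0)+O_{\mathbb P}(\sqrt n).$$
The last two terms are $o_{\mathbb P}(\rho n)$, and $w(s)\asymp\rho$. ∎

By (3.8), $H_n(\rho/B)=(1+O(1/B)+o_{\mathbb P}(1))\,\theta n$. Here and for the rest of this section, constants do not depend on $B$. Fix $0<\varepsilon<1/3$.

**Upper bound.** Since $\rho^2n\to\infty$, every cluster of size at least $\varepsilon\theta n$ has $W\rho/B\to\infty$. These clusters together contain at most $(1+o(1))H_n(\rho/B)$ vertices. Letting $B\to\infty$, they contain at most $(1+o_{\mathbb P}(1))\theta n$ vertices.

**Lower bound.** Let $n'=\lceil(1-\varepsilon)n\rceil$. Call a cluster at time $n'$ *large* if its weight is at least $B/\rho$, and let $\Lambda$ be the number of vertices in large clusters.

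For $W<B/\rho$ we have $1-e^{-W\rho/B^2}\le(2/B)(1-e^{-W\rho/B})$. Hence, with high probability,
$$\Lambda\ge H_{n'}(\rho/B^2)-(2/B)H_{n'}(\rho/B)\ge(1-O(1/B))\,\theta n'.$$
The large clusters have total weight $O(nU_{n'}(\rho/B))=O(\rho n)$ with high probability. So there are $O(\rho^2n/B)$ of them.

Suppose no cluster at time $n$ contains $(1-\varepsilon)\Lambda$ of these vertices. Then the large clusters can be split into two groups, each with at least $\varepsilon\Lambda$ vertices, that are not connected at time $n$.

Fix such a split. In either model, each vertex arriving after time $n'$ sends open edges to both groups with conditional probability at least $C^{-1}(\varepsilon\rho)^2$. The probability that some split stays disconnected is thus at most
$$2^{C\rho^2n/B}\exp(-C^{-1}\varepsilon^3\rho^2n),$$
which tends to 0 when $B$ is large.

Letting $B\to\infty$ and then $\varepsilon\to0$ gives $L_n=(1+o_{\mathbb P}(1))\theta n$. The upper bound then shows that the second largest cluster has size $o_{\mathbb P}(\theta n)$.

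For fixed $p>p_c$ this identifies $\theta(p)$ with $\lim L_n/n$. By monotonicity, $L_n/n\to0$ for $p\le p_c$. For $p=p_n$, the asymptotics of Section 4 give Theorem 2. ∎

## 6. Proof of Theorem 3

At criticality the oldest vertices matter. We first delete them, so that the urn starts in a known state with little noise, and then put them back.

### 6.1 Moments of the urn

A *$K$-cluster* at time $k$ is a cluster of the graph induced on $\{K+1,\dots,k\}$, with vertex weights unchanged. Samples $V_j\le K$ count as null, and $K=0$ gives the true clusters. Summing over $K$-clusters, put
$$x=\frac1{S_k}\sum W(W+\alpha)=\mathbb E_kY_1,\qquad y=\frac1{S_k}\sum W|\mathcal C|,\qquad T=\sum W^3,\qquad\Theta=1+\frac Tk .$$
Let $\mathcal R$ be the union of the true clusters meeting $\{1,\dots,K\}$, and let $R$ be its weight.

**Lemma 8.** Suppose $x\le B$, and put $\epsilon=k^{-1/2}+T^{2/3}/k$. The following hold with constants depending on $B$ but not on $K$.

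(a) Up to errors $O(k^{-1/2}+T^{4/3}/k^2)$,
$$k\,\mathbb E_k\Delta x=c+(a-d)x+bx^2,\qquad k\,\mathbb E_k\Delta y=\frac{1+m_1px}\lambda-(1-a-bx)y .$$
Both increments have second moment $O(\Theta^2/k^2)$.

(b) For the $K$-cluster $\mathcal C$ of a given vertex,
$$k\,\mathbb E_k\Delta W=W\big(a+bx+O(\epsilon)\big),\qquad k\,\mathbb E_k\Delta|\mathcal C|=W\big(m_1p/\lambda+by+O(\epsilon)\big).$$
Both increments have second moment $O(W\Theta/k)$.

(c) $\Delta T=\Xi+\Xi'$ with $\Xi,\Xi'\ge0$, where
$$k\,\mathbb E_k\Xi=3T\big(a+bx+O(\epsilon)\big),\qquad\mathbb E_k\Xi^2=O(T^{5/3}\Theta/k),\qquad\mathbb E_k\Xi'=O(1).$$

(d) $k\,\mathbb E_k\Delta R\le R\big(a+bx+O(k^{-1/2})\big)$.

*Proof.* We work before dilation, which supplies the term $\gamma$ in $a$ and does not affect the error bounds. We have $\mathbb E_kW_1=O(1)$ and $\mathbb E_kW_1^2=O(\Theta)$. Also $T=O(k^{3/2})$, because $\sum W^2=O(k)$.

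(a) The ideal increments of $S_kx$ and $S_ky$ are
$$1+\alpha+2\sum_j(\xi_j+\alpha)Y_j+\sum_{i\ne j}\xi_i\xi_jY_iY_j$$
and
$$1+\sum_j\xi_jY_j+\sum_j(\xi_j+\alpha)|\mathcal C_j|+\sum_{i\ne j}\xi_i\xi_jY_i|\mathcal C_j| .$$
Their means give the main terms.

Both the true and the ideal increments are $O(1+\sum W_j+\sum_{i<j}W_iW_j)$. This bound has second moment $O(\Theta^2)$. Its expectation on a collision is $O(\sum W^4/k^2)=O(T^{4/3}/k^2)$. Its expectation on irregular steps is $O(k^{-1/2})$ by (I2).

(b) Put $I_j=\alpha+\xi_j(1+\sum_{i\ne j}\xi_iY_i)$. The ideal increments are
$$\sum_j\mathbf 1_{\{V_j\in\mathcal C\}}I_j\qquad\text{and}\qquad\sum_j\mathbf 1_{\{V_j\in\mathcal C\}}\,\xi_j\Big(1+\sum_{i\ne j}\xi_i|\mathcal C_i|\Big).$$
These and the true increments are
$$O\Big(\sum_j\mathbf 1_{\{V_j\in\mathcal C\}}\Big(1+\sum_{i\ne j}W_i\Big)\Big),\tag{6.1}$$
which gives the second moments.

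Now condition on $V_j\in\mathcal C$. The expectation of $1+\sum_{i\ne j}W_i$ is $O(W^2/k)$ on collisions involving $j$. It is $O(T/k^2)=O(k^{-1/2})$ on other collisions, and $O(k^{-1/2})$ on irregular steps. Finally, $W^2\le T^{2/3}$.

(c) The weight of each changed cluster is a sum of weights of distinct old clusters, plus $O(1)$. Expand its cube. The new terms containing the square of an old weight sum to $\Xi=3\sum_{\mathcal C}W^2\Delta W$. The other new terms are nonnegative and multilinear in the $W_j$, so they have mean $O(1)$.

Part (b) gives $\mathbb E_k\Xi$. By (6.1), $\mathbb E_k\Xi^2=O(\Theta\sum W^5/k)=O(T^{5/3}\Theta/k)$.

(d) In a regular step with no collision outside $\mathcal R$, we have $\Delta R\le\sum_j\mathbf 1_{\{V_j\in\mathcal R\}}I_j$. The bound (6.1) always holds with $\mathcal R$ in place of $\mathcal C$. Given $V_j\in\mathcal R$, a collision outside $\mathcal R$ does not involve $j$. So only the $O(k^{-1/2})$ errors of (b) occur. ∎

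### 6.2 An a priori estimate

Fix $0<\vartheta<\pi$. For $p>p_c$ we consider only times $k\le e^{\vartheta/\omega}$. For $p\le p_c$ we consider all times. Suprema and sums below are over this range.

Let $\psi$ be as in (4.1), and let $\zeta=\psi'/\psi$. For $p$ near $p_c$ and $t$ in the corresponding range of $\log k$,
$$C^{-1}t\le\psi(t)\le Ce^{t/20},\qquad|\zeta(t)|\le C(1/t+|\omega|),\qquad\zeta'=-\zeta^2-\omega^2=-\psi^{-2}.\tag{6.2}$$
For $k\ge2$ put
$$\Gamma_k=\frac{\sqrt k}{\psi(\log k)},\qquad g_k=\psi(\log k)^{-2}=O(\log^{-2}k),\qquad z_k=\tfrac12-a-bx_k .$$
Lemma 8(a) becomes
$$k\,\mathbb E_k\Delta z_k=-z_k^2-\omega^2+O(k^{-1/2}+T_k^{4/3}/k^2).\tag{6.3}$$

We use three terms for a family of processes $X_k=X_k(p)$. In each case the condition must hold for every $\varepsilon>0$, for some $M$, and for all $p$ in some neighbourhood of $p_c$. The family is

* *bounded* if $\mathbb P(\sup_k|X_k|>M)\le\varepsilon$;
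* *negligible* if $\mathbb P(\sup_{k\ge M}|X_k|>\varepsilon)\le\varepsilon$;
* *Cauchy* if $\mathbb P(\sup_{j,k\ge M}|X_k-X_j|>\varepsilon)\le\varepsilon$.

**Proposition 9.**

(i) For the true clusters, $(z_k-\zeta(\log k))/g_k$ and $T_k/\Gamma_k^3$ are bounded.

(ii) For every large $K$ there is $M$ such that, for $p$ near $p_c$, the $K$-clusters satisfy $\sup_{k\ge M}T_k/\Gamma_k^3\le2K^{-1/4}$ with probability $1-O(K^{-1/4})$.

*Proof.* Work with $K$-clusters, with constants independent of $K$. At time $K$ there are none, so $z_K=(d-a)/2>0$. Let $t_0$ solve $\zeta(t_0)=z_K$. It stays bounded away from $0$ and $\infty$ as $p\to p_c$.

Let $\psi_k$ and $\zeta_k$ be the values of $\psi$ and $\zeta$ at $t_0+\log(k/K)$. Put $\hat g_k=\psi_k^{-2}$ and $\hat\Gamma_k=\sqrt k/\psi_k$. By (6.2),
$$\sum_{k\ge K}\hat g_k/k\le C_0,\qquad\psi_k=O\big((k/K)^{1/20}\big).$$

Let $h_k=\psi_k^2(z_k-\zeta_k)$, so that $h_K=0$, and let $\eta=\min(1,1/(4C_0))$. Stop at the first time when one of the following fails:
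$$|h_k|\le\eta,\qquad T_k\le K^{-1/4}\hat\Gamma_k^3,\qquad R_k\le K\hat\Gamma_k .\tag{6.4}$$
Before that time $x_k=O(1)$, and Lemma 8 applies with $\epsilon=O(\hat g_k)$.

We have $\Delta\zeta_k=-(\zeta_k^2+\omega^2)/k+O(k^{-2})$ and $\psi_{k+1}^2/\psi_k^2=1+2\zeta_k/k+O(k^{-2})$. Combining these with (6.3), the terms linear in $h_k$ cancel:
$$\mathbb E_k\Delta h_k=\big(-h_k^2+O(K^{-1/3})\big)\frac{\hat g_k}k,\qquad\operatorname{Var}_k\Delta h_k=O\Big(\frac{\psi_k^4\Theta^2}{k^2}\Big)=O\Big(K^{-1/2}\frac{\hat g_k}k\Big).$$
For large $K$ the accumulated drift is at most $\eta/2$ in absolute value. By Doob's inequality, the first condition causes stopping with probability $O(K^{-1/2})$.

Next, $\hat\Gamma_{k+1}/\hat\Gamma_k=1+(\frac12-\zeta_k)/k+O(k^{-2})$ and $a+bx_k=\frac12-\zeta_k+O(\hat g_k)$. So Lemma 8(c) and (d) give
$$\mathbb E_k\frac{T_{k+1}}{\hat\Gamma_{k+1}^3}\le\Big(1+\frac{C\hat g_k}k\Big)\frac{T_k}{\hat\Gamma_k^3}+\frac C{\hat\Gamma_k^3},\qquad\mathbb E_k\frac{R_{k+1}}{\hat\Gamma_{k+1}}\le\Big(1+\frac{C\hat g_k}k\Big)\frac{R_k}{\hat\Gamma_k}.$$
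Here $T_K=0$, $\sum_{k\ge K}\hat\Gamma_k^{-3}=O(K^{-1/2})$ and $R_K/\hat\Gamma_K=O(\sqrt K)$. By the maximal inequality for nonnegative supermartingales, the other two conditions cause stopping with probability $O(K^{-1/4})$. So (6.4) holds at all times with probability $1-O(K^{-1/4})$.

Now fix $K$. By (6.2), $\hat\Gamma_k/\Gamma_k$ is bounded above and below, and tends to 1 as $k\to\infty$ and $p\to p_c$. This proves (ii). Also $\zeta_k-\zeta(\log k)=O_K(g_k)$.

Passing from $K$-clusters to true clusters increases $x_k$ by at most $R_k(R_k+\alpha)/S_k=O_K(g_k)$. It increases $T_k$ by at most $R_k^3=O_K(\Gamma_k^3)$. Since $K$ can be arbitrarily large, (i) follows. ∎

### 6.3 Convergence

From now on all clusters are true clusters. We use two elementary facts.

**(F1)** If $|\mathbb E_k\Delta X_k|+\mathbb E_k(\Delta X_k)^2\le B_k/(k\log^2k)$ with $B_k$ adapted and bounded, then $X$ is Cauchy.

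To see this, stop when $B_k$ becomes large and apply Doob's inequality.

**(F2)** Suppose $X$ is bounded and $\Delta X_k=(-X_k/2+\varepsilon_k)/k+\Delta M_k$, with $\varepsilon_k$ negligible and $M_k$ Cauchy. Then $X$ is negligible.

Indeed, iterating the recursion for $X_k-(M_k-M_j)$ gives, for $k\ge j$,
$$|X_k|\le\sqrt{j/k}\,|X_j|+2\sup_{i\ge j}|\varepsilon_i|+2\sup_{i\ge j}|M_i-M_j| .$$

Consider the cluster $\mathcal C$ of a fixed vertex. By Proposition 9(i), $W/\Gamma_k$ is bounded. Up to bounded adapted factors, we also have
$$a+bx_k=\tfrac12-\zeta(\log k)+O(g_k),\qquad\epsilon=O(g_k),\qquad\Theta=O(\Gamma_k^3/k).$$
By Lemma 8(b), the increment of $W/\Gamma_k$ has conditional mean and second moment $O(g_k/k)$. So $W/\Gamma_k$ is Cauchy by (F1).

To pass from weight to size, define at $p_c$
$$y_*=2(1+m_1p_cx_*)/\lambda,\qquad\mu=2(m_1p_c/\lambda+by_*)>0 .$$
The process $x_k-x_*$ is negligible, and $y_k=O(x_k)$ is bounded. By Lemma 8(a), $y_k-y_*$ satisfies the hypotheses of (F2), its martingale part being Cauchy by (F1). So $y_k-y_*$ is negligible.

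By Lemma 8(b), $k\,\mathbb E_k\Delta(|\mathcal C|-\mu W)$ is now $W$ times a negligible quantity. Applying (F1) and (F2) in the same way shows that $(|\mathcal C|-\mu W)/\Gamma_k$ is negligible. Hence $|\mathcal C|/\Gamma_k$ is Cauchy.

By Proposition 9(ii), with probability $1-O(K^{-1/4})$, every cluster avoiding $\{1,\dots,K\}$ has size $O(K^{-1/12}\Gamma_k)$ for all $k\ge M$. So $L_k/\Gamma_k$ is uniformly approximated by a maximum of finitely many Cauchy processes, and is itself Cauchy.

Taking $p=p_c$ shows that $L_k/\Gamma_k$ converges almost surely to a finite limit $Z$.

Now let $p_n$ be as in Theorem 3, and choose $\vartheta$ so that time $n$ lies in the allowed range for large $n$. For fixed $M$ we have $L_M(p_n)=L_M(p_c)$ with probability tending to 1, and $\Gamma_M(p_n)\to\Gamma_M(p_c)$. The Cauchy property then gives $L_n(p_n)/\Gamma_n(p_n)\to Z$ in probability.

### 6.4 Positivity

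Let $p=p_c$. For true clusters $T_k\ge C^{-1}k$, so $\Theta=O(T_k/k)$. Lemma 8(c) gives
$$\mathbb E_k\Xi^2/T_k^2=O(T_k^{2/3}/k^2)=O(g_k/k).$$
Using $1/(1+t)\le1-t+t^2$ for $t\ge0$, we obtain
$$\mathbb E_k\frac{\Gamma_{k+1}^3}{T_{k+1}}\le\Big(1+\frac{B_k}{k\log^2k}\Big)\frac{\Gamma_k^3}{T_k},$$
where $B_k\ge0$ is adapted and $\sup_kB_k<\infty$ almost surely. The product of these factors converges, and dividing by its partial products gives a nonnegative supermartingale. Hence $\Upsilon=\liminf T_k/\Gamma_k^3>0$ almost surely.

On $\{Z=0\}$, the cluster of each fixed vertex has $W/\Gamma_k\to0$. So the clusters meeting $\{1,\dots,K\}$ contribute nothing to $\Upsilon$. By Proposition 9(ii),
$$\mathbb P(Z=0)\le\mathbb P(\Upsilon\le2K^{-1/4})+O(K^{-1/4}).$$
Letting $K\to\infty$ gives $Z>0$ almost surely. ∎

## References

1. S. Banerjee, S. Bhamidi, R. van der Hofstad, R. Ray, *Non-equilibrium coagulation processes and subcritical percolation on evolving networks*, arXiv:2512.15561.
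2. B. Bollobás, S. Janson, O. Riordan, *The phase transition in the uniformly grown random graph has infinite order*, Random Structures Algorithms 26 (2005).
3. B. Bollobás, O. Riordan, *Slow emergence of the giant component in the growing m-out graph*, Random Structures Algorithms 27 (2005).
4. D. Callaway, J. Hopcroft, J. Kleinberg, M. Newman, S. Strogatz, *Are randomly grown graphs really random?*, Phys. Rev. E 64 (2001), 041902.
5. C. Desmarais, C. Holmgren, S. Wagner, *Broadcasting induced colourings of random recursive trees and preferential attachment trees*, arXiv preprint, October 2021.
6. S. Dorogovtsev, J. Mendes, A. Samukhin, *Anomalous percolating properties of growing networks*, arXiv:cond-mat/0106141.
7. R. Durrett, *Rigorous result for the CHKNS random graph model*, Discrete Math. Theor. Comput. Sci. Proc. AC (2003), 95–104.
8. M. Eckhoff, P. Mörters, M. Ortgiese, *Near critical preferential attachment networks have small giant components*, arXiv:1712.00400.
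9. R. Hazra, R. van der Hofstad, R. Ray, *Percolation on preferential attachment models*, arXiv:2312.14085.
10. J. Jorritsma, P. Maillard, P. Mörters, *The critical percolation window in growing random graphs*, arXiv:2512.18937.
11. P. Krapivsky, B. Derrida, *Universal properties of growing networks*, arXiv:cond-mat/0408161.
12. O. Riordan, *The small giant component in scale-free random graphs*, Combin. Probab. Comput. 14 (2005).
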